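\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Mas}{\mathrm{Mas}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\wt}{\widetilde}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}

\begin{document}
\title{On the integral Floer homology of negative-definite plumbings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Heegaard Floer homology, with integer coefficients, of the boundary of any negative-definite plumbing tree of spheres is its lattice cohomology. This removes the hypothesis on bad vertices from a theorem of Ozsv\'ath and Szab\'o, and proves over $\Z$ a conjecture of N\'emethi which Zemke proved over $\Z/2\Z$. As an application, every finite abelian group is a direct summand of $HF^+$ of some integer homology sphere.
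\end{abstract}
\maketitle

\section{Introduction}

In \cite{OSplumb}, Ozsv\'ath and Szab\'o computed $HF^+$, over $\Z$, for the boundary of a negative-definite plumbing with at most one bad vertex. They also computed its even part when there are two bad vertices. N\'emethi extended the first result to almost rational graphs \cite{N1}. He then introduced lattice cohomology, a $\Z[U]$-module defined for every negative-definite tree, and conjectured that it agrees with Heegaard Floer homology \cite{N2}.

With coefficients in $\Z/2\Z$ this is now known. Ozsv\'ath, Stipsicz and Szab\'o constructed a spectral sequence from one theory to the other \cite{OSS1}, and Zemke proved that they are isomorphic for all plumbing trees \cite{Z1}. (See \cite{Khan} for the consequence for correction terms.) These arguments use the link surgery formula modulo two, and they give no information at odd primes. Over $\Z$, the conjecture has remained open beyond the cases of the first paragraph; compare \cite{DSS}. The purpose of this paper is to prove it.

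We first fix notation. A \emph{negative-definite graph} $G$ is a forest with integer weights whose intersection form is negative definite. Let $X(G)$ be the corresponding plumbing of disk bundles over spheres, and let $Y(G)$ be its boundary. For $\ft\in\Spinc(Y(G))$, let $\mathrm{Char}_\ft(G)$ be the set of first Chern classes of extensions of $\ft$ to $X(G)$.

The elements of $\mathrm{Char}_\ft(G)$ are the vertices of a cubulation of $\mathbb R^{|G|}$. Its cubes are the pairs $[K,E]$, where $E$ is a set of vertices of $G$; the corners of $[K,E]$ are the vectors $K_I=K+2\sum_{v\in I}\PD[v]$ with $I\subset E$. Set
\begin{equation}\label{eq:gr}
\gr[K,E]=|E|+\min_{I\subset E}\frac{K_I^2+|G|}{4}.
\end{equation}
The \emph{lattice complex} $CL(G,\ft)$ is the free $\Z[U]$-module on the cubes, graded by \eqref{eq:gr}, with $U$ of degree $-2$. Its differential is the cubical boundary, each term being multiplied by the power of $U$ which makes it homogeneous of degree $-1$.

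Let $\mathcal T_0^+=\Z[U,U^{-1}]/U\Z[U]$. The \emph{lattice cohomology} $\bigoplus_q\mathbb H^q(G,\ft)$ is the homology of the complex of finitely supported $\Z[U]$-linear maps $CL(G,\ft)\to\mathcal T^+_0$. Here $q$ is the dimension of the cubes. The summand $\mathbb H^0$ is the module $\mathbb H^+(G,\ft)$ of \cite{OSplumb}. We normalize the absolute grading on $CF^-$ so that the top generator of $HF^-(S^3)$ has degree zero.

\begin{theorem}\label{thm:main}
Let $G$ be any negative-definite graph, and let $\ft\in\Spinc(Y(G))$. Then $CF^-(Y(G),\ft)$ and $CL(G,\ft)$ are homotopy equivalent as absolutely graded complexes over $\Z[U]$. In particular, there is an isomorphism of graded $\Z[U]$-modules
$$HF^+(-Y(G),\ft)\cong\bigoplus_{q\ge0}\mathbb H^q(G,\ft).$$
\end{theorem}

\begin{remark}
For a graph with at most one bad vertex, $\mathbb H^q$ vanishes for $q>0$ \cite{N2}, and we recover the main theorem of \cite{OSplumb}. Since Theorem~\ref{thm:main} is an equivalence of free complexes, it holds with coefficients in any ring.
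\end{remark}

The integral statement contains more than its reduction modulo two, as the next result shows.

\begin{theorem}\label{thm:torsion}
For every finite abelian group $A$ there is a negative-definite tree $G$ such that $Y(G)$ is an integer homology sphere and $A$ is a direct summand of both $HF^-(Y(G))$ and $HF^+(-Y(G))$.
\end{theorem}

Jabuka and Mark found torsion in the Floer homology of the product of a surface with a circle \cite{JM}. We do not know of an earlier example among rational homology spheres.

The proof of Theorem~\ref{thm:main} builds $Y(G)$ by two operations on knots: forming connected sums, and passing to the dual knot of a surgery. Connected sums and surgery were used in this way for knots in $L$-spaces in \cite{OSS2}, and Niemi-Colvin studied the lattice counterparts of both operations \cite{NC}. Outside of $L$-spaces, one has to follow the ``flip map'' of the mapping cone formula \cite{OSint} along with the knot complex. Modulo two, the dual knot complex was computed by Hedden and Levine \cite{HL}, and formulas for both operations which include the flip map are due to Zemke \cite{Z2}. We also borrow from \cite{Z3} the idea of regarding the mapping cone as a complex of Lagrangians.

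What is new here is a proof of these two formulas in which no signs have to be computed. For a connected sum, we show that the unknown correction to the flip map is independent of the first summand, and then take that summand to be the unknot. For the dual knot, we show that the unknown coefficients are integers not divisible by any prime.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:calc} contains the calculations which prove Theorem~\ref{thm:torsion}, and ends with some questions that we leave open.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We prove a stronger statement, Theorem~\ref{thm:knots} below, which concerns knots. Some language is needed to formulate it.

\subsection{Weighted complexes}

It is convenient to set $U=1$ and remember the gradings. Let $C$ be a $\Z/2\Z$-graded complex of free abelian groups with a homogeneous basis. A \emph{weight} on $C$ is a function $g$ from the basis to $\Q$ such that:
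\begin{itemize}
\item $g(\x)-g(\y)$ is an integer, which is even exactly when $\x$ and $\y$ have the same parity;
\item only finitely many basis elements have weight above any given number;
\item the differential lowers weight by at most one.
\end{itemize}
The weight of a chain is the least weight of its terms. Inserting powers of $U$ turns $(C,g)$ into a graded complex over $\Z[U]$, which we call $C[U]$. Morphisms are the chain maps which come from degree-zero maps of these complexes, so they do not lower weight. Homotopies raise weight by at least one. When $C$ has two weights, we impose these conditions for both. An \emph{equivalence} is a homotopy equivalence in this sense.

Let $\widehat C$ be the complex obtained by keeping only the terms of the differential which lower every weight by exactly one. A morphism which induces an isomorphism on the homology of $\widehat C$ is an equivalence. Indeed, the hat complex of its cone is free and acyclic, hence contractible. The usual geometric series corrects the contraction to one of the whole cone, and the series is finite on each element.

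A \emph{string} is a sequence $(C_x)_{x\in\Z}$ of complexes with two weights $g,g'$, together with equivalences
$$f_x\colon(C_x,g')\longrightarrow(C_{x+1},g).$$
Two strings are \emph{equivalent} if there are equivalences between their terms which commute with the $f_x$ up to homotopy and sign. The signs can always be removed by changing the signs of these equivalences one after another. Tensor products of strings are taken term by term, adding the weights. A single complex $C$ with weights $(g_x)_{x\in\Z}$ defines a \emph{constant string}, with $C_x=(C,g_x,g_{x+1})$ and $f_x=\mathrm{id}$.

\subsection{The string of a knot}

We use the following standard facts about Heegaard Floer complexes over $\Z$. A system of curves which is repeated in a diagram is always replaced by a small Hamiltonian translate. We suppress the signs in the $A_\infty$ relations; no argument depends on their values.

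\begin{enumerate}
\item[(F1)] Counts of holomorphic polygons define maps $m_k$ satisfying the $A_\infty$ relations. For a diagram of $\#^n(S^1\times S^2)$, the torsion summand of the complex is equivalent to $\Lambda^*\Z^n$ with zero differential, so it has a \emph{top class}, unique up to sign. The same holds with two basepoints which represent an unknot. If two systems of curves are related by handleslides and isotopies, multiplication by their top class is the equivalence associated with these moves, and it takes top classes to top classes. See \cite{OSdisk,OSknot}, and \cite{Se,AM} for the orientations.

\item[(F2)] The equivalences associated with pointed Heegaard moves and diffeomorphisms are natural up to homotopy and sign \cite[Theorem 1.3 and Corollary 1.5]{Ga}.

\item[(F3)] Form the connected sum of a diagram, at any point and with a long neck, with a diagram consisting of translates of one system of curves. Let $\Theta$ denote the top generators of the latter. Then $\x\mapsto\x\times\Theta$ is a chain map, and it commutes with $m_2$ \cite[Section 6]{OSprop}, \cite[Section 4]{OSfour}.

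\item[(F4)] Suppose a triple diagram represents a two-handle cobordism $V$. If $\psi$ is a triangle from $\y$ to $\x$ whose third vertex is a top generator, and $p$ is a basepoint, then
$$\gr_p(\x)-\gr_p(\y)=2n_p(\psi)-\Mas(\psi)+\frac{c_1(\fs_p(\psi))^2-2\chi(V)-3\sigma(V)}4$$
\cite[Section 7]{OSfour}. Absolute gradings add under connected sum \cite{OSabs}. For two basepoints $w,z$, the class $\fs_z(\psi)-\fs_w(\psi)$ is Poincar\'e dual to the surface in $V$ swept out by the knots which they define \cite[Section 3]{Z4}.
\end{enumerate}

Let $J$ be an oriented knot in a rational homology sphere $Y$. Let $(\Sigma,\alpha,\beta,w,z)$ be a diagram for it, with the convention that $\fs_z(\x)-\fs_w(\x)=\PD[J]$. Counting all disks gives a complex $CF(\alpha,\beta)$ with two weights, the absolute gradings $\gr_w$ and $\gr_z$. Either weight recovers $CF^-(Y)$. For $\ft\in\Spinc(Y)$, let $C_x$ be the summand on which $\fs_w=\ft+x\,\PD[J]$.

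The half of $J$ in the $\alpha$-handlebody is isotopic to an arc $e\subset\Sigma-\alpha$ joining $w$ and $z$. Pushing $z$ to $w$ along this half of $J$ defines, by (F2), the \emph{flip map}
$$f_x\colon(C_x,\gr_z)\longrightarrow(C_{x+1},\gr_w).$$
To compute it, choose curves $\beta'$ for the $\beta$-handlebody which miss $e$. Let $\theta_w,\theta_z\in CF(\beta,\beta')$ be the top classes for the two basepoints. On $CF(\alpha,\beta')$ the pushing map is the identity, so
\begin{equation}\label{eq:flip}
f_x\simeq\pm\, m_2(\cdot,\theta_w)^{-1}\circ m_2(\cdot,\theta_z).
\end{equation}

We write $\mathcal S(Y,J,\ft)$ for the resulting string. A doubly pointed Heegaard move induces an equivalence for both weights, which is the natural map for each basepoint separately. By (F2), therefore, $\mathcal S(Y,J,\ft)$ is independent of the diagram up to equivalence. For the unknot in $S^3$, it is the constant string $\Z$ with all weights zero.

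Now choose a root in each component of $G$. Let $\Delta\subset X(G)$ be the boundary connected sum of the fiber disks over the roots, and let $J(G)=\partial\Delta$. Let $\mathcal L(G,\ft)$ be the constant string given by the cubical chain complex on $\mathrm{Char}_\ft(G)$, with weights
$$g_x[K,E]=\gr[K+2x\,\PD[\Delta],E].$$

\begin{theorem}\label{thm:knots}
For every rooted negative-definite graph $G$ and every $\ft$, the strings $\mathcal S(Y(G),J(G),\ft)$ and $\mathcal L(G,\ft)$ are equivalent.
\end{theorem}

The proof rests on Propositions~\ref{prop:sum} and~\ref{prop:dual}.

\subsection{Connected sums}

\begin{prop}\label{prop:sum}
For knots $J_1,J_2$ in rational homology spheres $Y_1,Y_2$, there is an equivalence
$$\mathcal S(Y_1\#Y_2,J_1\#J_2,\ft_1\#\ft_2)\simeq\mathcal S(Y_1,J_1,\ft_1)\otimes\mathcal S(Y_2,J_2,\ft_2).$$
\end{prop}

\begin{proof}
Choose diagrams $(\Sigma_i,\alpha_i,\beta_i,w_i,z_i)$, arcs $e_i$ and curves $\beta_i'$ as above, with $e_1$ crossing $\beta_1$ just once. Join $\Sigma_1$ and $\Sigma_2$ by a neck near $z_1$ and $w_2$. Let $p$ be a point in the neck, and put $w=w_1$ and $z=z_2$. We write unions of systems of curves by juxtaposition. Then $(\alpha_1\alpha_2,\beta_1\beta_2,w,z)$ represents $J_1\#J_2$, and $\beta_1'\beta_2'$ misses its arc $e_1\cup e_2$.

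Put $C_i=CF(\alpha_i,\beta_i)$ and $C_i'=CF(\alpha_i,\beta_i')$. By (F3) there are chain maps
$$i_1\colon C_1\to CF(\alpha_1\alpha_2,\beta_1\alpha_2),\qquad i_2\colon C_2\to CF(\beta_1\alpha_2,\beta_1\beta_2).$$
In the target of $i_1$, the points $p$ and $z$ lie in the same region. In the target of $i_2$, so do $w$ and $p$. Hence
$$\kappa(\xi\otimes\zeta)=m_2(i_1\xi,i_2\zeta)$$
is a morphism for both weights.

The map $\kappa$ is the K\"unneth equivalence of \cite[Section 7]{OSknot}. To see that it is an equivalence, filter the hat complexes by the multiplicity at $p$. The associated graded objects count polygons missing the neck, so there $\kappa$ is a tensor product of two multiplications by top classes. In the same way, we get maps $i_1',i_2'$ and an equivalence $\kappa'\colon C_1'\otimes C_2'\to CF(\alpha_1\alpha_2,\beta_1'\beta_2')$.

Fix $q\in\{w,z\}$, and use only the corresponding weight. Let $\theta_q$ be the top class of $(\beta_1\beta_2,\beta_1'\beta_2')$, and let $\theta^1_q$ be the top class of $(\beta_1,\beta_1')$ for the basepoint $q_1$. We claim that there is a morphism $h_q\colon C_2\to C_2'$, \emph{independent of $\alpha_1$}, such that
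\begin{equation}\label{eq:h}
m_2\big(\kappa(\xi\otimes\zeta),\theta_q\big)\simeq\kappa'\big(m_2(\xi,\theta^1_q)\otimes h_q\zeta\big)
\end{equation}
as maps on $C_1\otimes C_2$.

Let $M$ be the torsion part of $CF(\beta_1'\alpha_2,\beta_1'\beta_2')$. By (F1), left multiplication by $\theta^1_q\times\Theta$ is an equivalence from $M$ to the torsion part of $CF(\beta_1\alpha_2,\beta_1'\beta_2')$. So there is a morphism $S\colon C_2\to M$ with
$$m_2(i_2\zeta,\theta_q)\simeq m_2(\theta^1_q\times\Theta,S\zeta).$$
The curves $\alpha_1$ play no part in the definition of $S$. By associativity and (F3), the left side of \eqref{eq:h} is homotopic to $m_2(i_1'\xi',S\zeta)$, where $\xi'=m_2(\xi,\theta^1_q)$.

For a closed curve $\gamma\subset\Sigma_1$, let $A_\gamma$ be the usual homology action. It counts each disk with the intersection number of $\gamma$ and the boundary of the disk on $\beta_1'\beta_2'$. Choose curves $\gamma_j$ dual to those of $\beta_1'$. For a set $I$ of indices, let $A_I$ be the composite of the $A_{\gamma_j}$ with $j\in I$. Then the sum of the maps $A_Ii_2'$ is an equivalence $\bigoplus_IC_2'\to M$, with the evident shifts of weight. This can be checked on hat complexes, where the diagram is a product. Thus $S\simeq\sum_IA_Ii_2'h_I$ for some maps $h_I\colon C_2\to C_2'$.

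Counting triangles with the same intersection numbers gives a homotopy
$$m_2(\cdot,A_\gamma\,\cdot)\simeq\pm A_\gamma\, m_2(\cdot,\cdot).$$
On $CF(\alpha_1\alpha_2,\beta_1'\beta_2')$, the map $A_\gamma$ is null-homotopic. Indeed, the underlying manifold is a rational homology sphere, so the intersection number for a disk from $\x$ to $\y$ has the form $F(\x)-F(\y)$ for an integer-valued function $F$, and multiplication by $F$ is a null-homotopy. So only the term $I=\emptyset$ survives, and \eqref{eq:h} holds with $h_q=h_\emptyset$.

Now replace $\alpha_1$ by curves geometrically dual to $\beta_1$ which miss both of the arcs joining $w_1$ and $z_1$. This makes $J_1$ the unknot in $S^3$, and it does not change $h_w$ or $h_z$. In this case all the other maps in \eqref{eq:h} are equivalences, so $h_w$ and $h_z$ are too. Let $\mathcal N$ be the string with the same terms as $\mathcal S(Y_2,J_2,\ft_2)$, and with the maps $h_w^{-1}h_z$ in place of the flip maps. Equations \eqref{eq:flip} and \eqref{eq:h} show that, for every $\alpha_1$,
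$$\mathcal S(Y_1\#Y_2,J_1\#J_2,\ft_1\#\ft_2)\simeq\mathcal S(Y_1,J_1,\ft_1)\otimes\mathcal N.$$
For the unknot, this says that $\mathcal N\simeq\mathcal S(Y_2,J_2,\ft_2)$. The proposition follows.
\end{proof}

\subsection{Dual knots}

Let $W$ be a negative-definite cobordism from $Y$ to a rational homology sphere $Y'$, given by attaching a two-handle along $J$. Let $D$ be the core and $D'$ the cocore of the handle. Let $J'=\partial D'$, with either orientation. Orient the disks so that $\PD[D]$ restricts to $\PD[J]$ and $\PD[D']$ restricts to $\PD[J']$. Fix $\fu\in\Spinc(W)$, and put
$$\fu_{x,y}=\fu+x\,\PD[D]+y\,\PD[D'],\qquad\epsilon(\fv)=\frac{c_1(\fv)^2+1}4,\qquad\epsilon(x,y)=\epsilon(\fu_{x,y}).$$

Let $(C_x,f_x)$ be a string equivalent to $\mathcal S(Y,J,\fu|_Y)$, with weights $g,g'$. Let $A_x$ and $B_x$ be copies of $C_x$, and put $\A=\bigoplus A_x$ and $\B=\bigoplus B_x$. Define $\X$ to be the cone of the map $\A\to\B$ which is the identity from $A_x$ to $B_x$ and $-f_x$ from $A_x$ to $B_{x+1}$. For each $y\in\Z$, give $\X$ the weight
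\begin{equation}\label{eq:weights}
g_y=\begin{cases}1+\min\big(g+\epsilon(x,y),\ g'+\epsilon(x+1,y)\big)&\text{on }A_x,\\ g+\epsilon(x,y)&\text{on }B_x.\end{cases}
\end{equation}
The two arguments of the minimum are congruent modulo two, by (F4). The finiteness condition holds because $W$ is negative definite.

An equivalence of strings, together with its homotopies, induces a single map of cones. This map is an equivalence for each pair of weights $(g_y,g_{y+1})$. So the constant string $(\X,g_y)$ is well defined up to equivalence.

\begin{prop}\label{prop:dual}
The string $\mathcal S(Y',J',\fu|_{Y'})$ is equivalent to the constant string $(\X,g_y)$.
\end{prop}

We first construct a comparison map, and then show that it is an equivalence.

\medskip\noindent\textbf{The diagram.}
Take a diagram for $Y$ of genus $n\ge3$, with $\beta$-curves $\mu,\beta_2,\dots,\beta_n$, where $\mu$ is a meridian of $J$. Let $\lambda$ be a curve representing the framing, which meets $\mu$ once and misses the $\beta_i$. Let $T$ be a punctured torus around $\mu\cup\lambda$. A curve in $T$ will also denote the system obtained by adding to it translates of $\beta_2,\dots,\beta_n$.

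Let $R$ be a small square around $\mu\cap\lambda$ which misses $\alpha$. Label its corners $p_{ab}$, where $a\in\{0,1\}$ records the side of $\mu$ and $b\in\{0,1\}$ the side of $\lambda$. We choose the labels so that $(\alpha,\mu,p_{0b},p_{1b})$ represents $J$ and $(\alpha,\lambda,p_{a0},p_{a1})$ represents $J'$.

Let $\nu$ be a nearby copy of $\mu$, disjoint from $\mu$ and $R$. We may assume that $\alpha$ crosses an annulus containing $\mu$ and $\nu$ in straight parallel segments. Take disjoint thin annuli around $\mu$ and $\nu$, the first containing $R$. For a large integer $N$, modify $\lambda$ so that:
\begin{itemize}
\item it winds $2N$ times around the first annulus, $N$ times on each side of $\mu$;
\item it winds $2N$ times in the opposite direction around the second annulus, $N$ times on each side of $\nu$;
\item between the two annuli it is parallel to $\alpha$.
\end{itemize}
The framing does not change. Choose the direction so that the thin triangles in the first annulus are triangles for $(\alpha,\lambda,\mu)$. Those in the second annulus are then triangles for $(\alpha,\nu,\lambda)$.

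Let $\mu'$ be obtained from $\nu$ by two finger moves in $T-R$, one in each direction, each ending just past $\mu$. It meets $\nu$ in two points. Let $\lambda'$ be a copy of $\lambda$ which misses $R$, wound so that $(\lambda,\lambda',\mu,\mu')$ is weakly admissible for each corner. Let $\theta_a\in CF(\mu,\mu')$ and $\eta_b\in CF(\lambda,\lambda')$ be the top classes for the basepoint $p_{ab}$. As the notation indicates, each depends on only one of the indices. By \eqref{eq:flip}, they compute the flip maps of $J$ and $J'$.

\medskip\noindent\textbf{Lifts.}
We keep track of $\Spinc$ structures by working in the cover of $\mathrm{Sym}^n(\Sigma)$ with deck group $H_1(\Sigma)/\langle\beta_2,\dots,\beta_n\rangle$. A tilde denotes a lift of a Heegaard torus. For two lifts, $CF$ denotes the complex on their intersection points. For parallel curves in $T$ there are infinitely many such points, and we allow infinite sums. A chain downstairs then lifts to its full preimage.

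Fix $\wt\alpha,\wt\lambda_0,\wt\mu_0$ so that their triangles represent $\fu$ for the basepoint $p_{00}$. Define further lifts by requiring that $\theta_a$ lift to $CF(\wt\mu_x,\wt\mu'_{x+a})$ and that $\eta_b$ lift to $CF(\wt\lambda_y,\wt\lambda'_{y+b})$. Let $\wt\nu_x$ be the lift of $\nu$ which meets $\wt\mu'_x$. It meets no other $\wt\mu'_{x'}$, and no $\wt\mu_{x'}$.

Composing a triangle with $\theta_a$ or $\eta_b$ does not change its $\Spinc$ structure for the basepoint $p_{ab}$. So by (F4), the triangles for $(\wt\alpha,\wt\lambda_y,\wt\mu_x)$ represent $\fu_{x+a,y+b}$ for that basepoint. In particular, $CF(\wt\alpha,\wt\mu_x)$ and $CF(\wt\alpha,\wt\lambda_y)$ are the terms of the strings of $J$ and $J'$.

Two lifted polygons with the same vertices differ by multiples of $\Sigma$ and of the thin domains between translates of the $\beta_i$. Moving a vertex to another lift of $\theta_a$ or $\eta_b$ adds a periodic domain with multiplicities of both signs. So each coefficient in each polygon count below is a finite sum. The pair $(\nu,\mu)$ is not admissible, but this causes no trouble: in the polygons which involve both curves, they are separated by a side on a fixed lift of $\lambda$.

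\medskip\noindent\textbf{Weights.}
Fix $y$ and a corner $p_{ab}$. We give the complexes $CF(\wt\alpha,\cdot)$ their absolute gradings for this basepoint, shifted by
$$0\ \text{ for }\wt\lambda_y,\ \wt\lambda'_{y+b};\qquad\epsilon(x+a,y+b)+1\ \text{ for }\wt\mu_x;\qquad\epsilon(x,y+b)\ \text{ for }\wt\mu'_x,\ \wt\nu_x.$$
The quantity $\Mas-2n_{p_{ab}}$ is additive, and it vanishes on $\Sigma$ and on the thin periodic domains. So the generators for all the other pairs of lifts acquire weights, in such a way that $m_k$ raises total weight by at least $k-2$.

The triple $(\alpha,\lambda,\mu)$ represents $W$ with its orientation reversed. By (F4), therefore, the top generator of $CF(\wt\lambda_y,\wt\mu_x)$ has weight $0$ at all four corners. Handleslide maps preserve absolute gradings. It follows that, at $p_{ab}$:
\begin{itemize}
\item $\theta_a$ and the top class of $CF(\wt\lambda_y,\wt\mu'_x)$ have weight $-1$;
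\item $\eta_b$ and the top class of $CF(\wt\nu_x,\wt\mu'_x)$ have weight $0$.
\end{itemize}

The top generator $\tau_x$ of $CF(\wt\nu_x,\wt\lambda_y)$ also has weight $0$. To see this, isotope $\mu'$ back to a small translate of $\nu$. There is then a small triangle of index zero, missing $R$, whose inputs are $\tau_x$ and the top generator for $(\lambda,\mu')$. Its output lies one degree below the top class for $(\nu,\mu')$.

\medskip\noindent\textbf{The comparison map.}
For a lift $L$ of $\alpha$, $\nu$, $\lambda$ or $\lambda'$, put
$$\X(L)=\prod_xCF(L,\wt\mu_x)\oplus\prod_xCF(L,\wt\mu'_x).$$
Its differential is $\partial+m_2(\cdot,\theta)$, where $\theta=\theta_0-\theta_1$. For each $b$ it has a weight, defined on the first product as the smaller of the weights at $p_{0b}$ and $p_{1b}$. We consider only elements whose weight is bounded below. By \eqref{eq:flip}, $\X(\wt\alpha)$ is a model for $\X$ with the weights $g_y$ and $g_{y+1}$, and from now on we use this model.

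For $\xi\in CF(L,L')$ and $\zeta\in\X(L')$, put
$$\xi*\zeta=m_2(\xi,\zeta)+m_3(\xi,\zeta,\theta)\in\X(L).$$
This is a chain map, and it is associative up to a homotopy given by $m_3$ and $m_4$. It respects weights, since neither $L$ nor $L'$ separates $p_{0b}$ from $p_{1b}$.

Let $L=\wt\lambda_y$ or $L=\wt\lambda'_y$. By (F1), each factor of $\X(L)$ is equivalent to an exterior algebra. Its top class has weight $0$ in the first product and $-1$ in the second, and $m_2(\cdot,\theta_a)$ takes top classes to top classes. So the even cycles of weight at least $0$, modulo boundaries of chains of weight at least $1$, form the kernel of a map
$$\prod_x\Z\to\prod_x\Z,\qquad(c_x)\mapsto(\pm c_x\pm c_{x-1}).$$
This kernel is $\Z$. For $\wt\lambda_y$, the same holds for either of the two weights, and for both at once. A cycle is a generator exactly when its components in the first product are top classes.

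Choose generators $\Theta_y\in\X(\wt\lambda_y)$ and $\Theta_y'\in\X(\wt\lambda'_y)$, and define
$$\Phi_y=(\cdot)*\Theta_y\colon CF(\wt\alpha,\wt\lambda_y)\to\X,\qquad\Phi'_y=(\cdot)*\Theta'_y.$$
The cycle $\eta_b*\Theta'_{y+b}$ is a generator for the weight $g_{y+b}$, so it is homologous to $\pm\Theta_y$. Hence $\Phi'_{y+b}\circ m_2(\cdot,\eta_b)\simeq\pm\Phi_y$. Comparing with \eqref{eq:flip}, we obtain
\begin{equation}\label{eq:commute}
\Phi_{y+1}\circ f'_y\simeq\pm\Phi_y,
\end{equation}
where $f'_y$ is the flip map of $J'$. It remains to show that, for large $N$, each $\Phi_y$ is an equivalence.

Fix $y$. Let $Q$ be the cone of the $\A$-component of $\Phi_y$, shifted so that the summand $CF(\wt\alpha,\wt\lambda_y)$ keeps its weights. The $\B$-component of $\Phi_y$ and the differential $\A\to\B$ together define a morphism $\delta\colon Q\to\B$. Up to a shift, $\delta$ has the same cone as $\Phi_y$.

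Put $\B^\nu=\bigoplus_xCF(\wt\alpha,\wt\nu_x)$, and let $\Theta^\A$ be the component of $\Theta_y$ in the first product. Since $\nu$ misses $\mu$, the formula
$$j(\xi)=\big(m_2(\xi,\tau_x),\ m_3(\xi,\tau_x,\Theta^\A)\big),\qquad\xi\in CF(\wt\alpha,\wt\nu_x),$$
defines a morphism $j\colon\B^\nu\to Q$. By associativity, $\delta j(\xi)$ is homotopic to $m_2(\xi,\tau_x*\Theta_y)$.

Now $\tau_x*\Theta_y$ is a cycle of weight at least $0$ in $\X(\wt\nu_x)=CF(\wt\nu_x,\wt\mu'_x)$. It is therefore a sum of lifts of the top generator. The bigons between $\nu$ and $\mu'$ force consecutive lifts to have equal coefficients, so it is an integer multiple $c_x$ of the top class. We conclude that
\begin{equation}\label{eq:cx}
\delta\circ j\simeq\bigoplus_xc_x\cdot\big(\text{an equivalence }CF(\wt\alpha,\wt\nu_x)\to B_x\big).
\end{equation}

The next lemma adapts the area filtration and the winding argument of \cite[Section 9]{OSprop} and \cite[Section 4]{OSknot}. Degrees in hat complexes will be measured by the first weight.

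\begin{lemma}\label{lem:wind}
Given $d$, for all sufficiently large $N$ and all $\fu$ and $y$, the hat complex of the cone of $j$ has no homology in degrees $\ge d$.
\end{lemma}

\begin{proof}
Give $\Sigma$ an area measure which vanishes on the two thin annuli and on thin neighborhoods of the $\beta_i$, and is positive elsewhere. The area of a lifted polygon is determined by its vertices and its index. So area defines a filtration on the hat complex of the cone, finite in each degree. The associated graded differential counts polygons of area zero, and these are exactly the thin triangles in the two annuli, each counted with sign $\pm1$.

Consider a generator of $CF(\wt\alpha,\wt\lambda_y)$. If its $\lambda$-coordinate lies in the first annulus, a thin triangle pairs it with a generator of $\A$. This triangle lies on one side of $\mu$, so for each $b$ one of its multiplicities at $p_{0b}$ and $p_{1b}$ is zero. By \eqref{eq:weights}, it preserves both weights. If the $\lambda$-coordinate lies in the second annulus, a thin triangle missing $R$ pairs the generator with one of $\B^\nu$. All these pairs cancel. It suffices to show that the weights of the unpaired generators tend uniformly to $-\infty$ with $N$.

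Let $\psi$ be any triangle for $(\alpha,\lambda,\mu)$, with output $\x$ and with the top generator as its second input. Put $\fv=\fs_{p_{00}}(\psi)$ and $k=n_{p_{00}}(\psi)-n_{p_{10}}(\psi)$. Applying (F4) at these two corners gives
\begin{equation}\label{eq:k}
2k=\gr_w(\x)-\gr_z(\x)+\epsilon(\fv)-\epsilon(\fv+\PD[D]).
\end{equation}
The class $\PD[D]$ spans the negative-definite space $H^2(W;\Q)$. So $k$ determines $\fv$ once $\x$ is given, and $\epsilon(\fv)\le-ck^2+c'$ for positive constants $c,c'$ independent of $N$.

\emph{Generators of $\A$.} Such a generator is a pair $(\x,\fv)$, and \eqref{eq:k} assigns it an integer $k$. If its weight is bounded below, then $k$ is bounded independently of $N$. The thin triangles with output $\x$ realize every $k$ with $|k|<N-1$. So the generator is paired when $N$ is large.

\emph{Generators of $\B^\nu$.} Such a generator lies on the same lifted $\alpha$-segment as a generator of $\A$ in an adjacent lift of $\mu$. If its weight is bounded below, then the integer $k$ of this neighbor is again bounded. Between its crossings with $\mu$ and $\nu$, the curve $\lambda$ makes $N$ turns in each direction. So the lifted segment lies a bounded number of turns from $\tau_x$, and the generator is paired when $N$ is large.

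\emph{Generators outside the annuli.} There remain the generators $\y$ of $CF(\alpha,\lambda)$ whose $\lambda$-coordinate lies outside both annuli. They form a finite set independent of $N$. For each of them, fix a triangle $\psi_0$ from $\y$ to some $\x$ in the diagram with $N=0$.

The multiplicity of $\partial\psi_0$ along $\lambda$ jumps by one at $\mu\cap\lambda$. So the winding changes the homology class of this part of the boundary by $\pm N\mu$. Adding $\mp N\mu$ to the boundary on $\mu$ gives a triangle $\psi_N$ with the same vertices. It differs from $\psi_0$ only in the annulus containing $\mu$ and $\nu$, and it has $|k|=N+O(1)$. Its multiplicities are $O(N)$, and all but boundedly many of the regions in this annulus are squares. So $\Mas(\psi_N)=O(N)$, by the index formula of \cite{Sa}. Now (F4) gives
$$\gr(\y)=\gr_w(\x)+\epsilon(\fv)+1+\Mas(\psi_N)-2n_{p_{00}}(\psi_N)\le-cN^2+O(N).\qedhere$$
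\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
Fix $y$ and $d$. Only finitely many $B_x$ contain a generator of weight at least $d-1$. For these $x$, the map $A_x[U]\to B_x[U]$ agrees in sufficiently low degrees with an isomorphism of $HF^\infty(Y,\fu_{x,y}|_Y)=\Z[U,U^{-1}]$. Hence there is a number $d'<d$, independent of $N$, such that each of these maps is nonzero on homology modulo every prime in some degree above $d'$.

By Lemma~\ref{lem:wind}, we can choose $N$ so large that $j$ is an isomorphism on the homology of the hat complexes in all degrees $\ge d'-3$. Filtering by powers of $U$ and by the second weight, we see that $\B^\nu[U]\to Q[U]$ is an isomorphism on homology in degrees $\ge d'-1$, with any coefficients.

Suppose that a prime $\ell$ divides $c_x$ for one of the chosen $x$. By \eqref{eq:cx}, the $B_x$-component of $\delta$ vanishes on homology modulo $\ell$ in these degrees. But the map $A_x\to B_x$ factors through this component, a contradiction. So $c_x=\pm1$ for all the chosen $x$. It follows from \eqref{eq:cx} that $\delta$, and hence $\Phi_y$, is an isomorphism on hat homology in degrees above $d$.

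The hat homologies of the source and target of $\Phi_y$ do not depend on $N$, and that of the source is finitely generated. Since $d$ was arbitrary, that of the target is finitely generated as well. Now take $d$ below the degrees of both groups. Then $\Phi_y$ is an equivalence for large $N$.

Up to relabeling, these choices depend only on $\fu_{0,y}|_{Y'}$, which takes finitely many values. So one $N$ works for all $y$. By \eqref{eq:commute}, the maps $\Phi_y$ form an equivalence of strings.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
We use induction on $|G|$. The empty graph corresponds to the unknot in $S^3$. If $G$ is disconnected, then $\mathcal L(G,\ft)$ is the tensor product of the strings of its components, and the result follows from Proposition~\ref{prop:sum}.

Suppose that $G$ is connected, with root $v$. Root the components of $G_0=G-v$ at the neighbors of $v$, and let $\Delta_0$ be the corresponding disk. Then $X(G)=X(G_0)\cup W$, where $W$ is a negative-definite two-handle cobordism along $J(G_0)$. The sphere $v$ is $\Delta_0\cup D$, and the fiber disk over $v$ is $D'$. Thus $J(G)$ is the dual knot.

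Choose $\fu\in\Spinc(W)$ extending $\ft$, and let $\ft_0=\fu|_{Y(G_0)}$. By induction and Proposition~\ref{prop:dual}, the string of $J(G)$ is equivalent to the constant string $\X$ formed from $\mathcal L(G_0,\ft_0)$. Since the maps $f_x$ of the latter are identities, $\X$ is the cubical chain complex of $\mathbb R^{|G_0|}\times\mathbb R$.

To a vertex $(K,x)$, associate the characteristic vector on $X(G)$ obtained by gluing $K+2x\,\PD[\Delta_0]$ to $c_1(\fu_{x,0})$, the gluing being that of the corresponding $\Spinc$ structures. Increasing $x$ by one adds $2\PD[v]$, so this is a bijection onto $\mathrm{Char}_\ft(G)$ which preserves the cubulations. Increasing $y$ by one adds $2\PD[D']$. Finally, squares of characteristic vectors add under gluing along a rational homology sphere. So \eqref{eq:weights} is precisely the weight $g_y$ of $\mathcal L(G,\ft)$: the summands $B_x$ give the cubes $[K,E]$ with $v\notin E$, and the summands $A_x$ give those with $v\in E$.
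\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the terms with $x=0$ in Theorem~\ref{thm:knots}, keep only the first weight, and insert powers of $U$. This gives $CF^-(Y(G),\ft)\simeq CL(G,\ft)$. The second statement follows by duality, since $CF^+(-Y,\ft)$ is the complex of $\Z[U]$-linear maps from $CF^-(Y,\ft)$ to $\mathcal T_0^+$.
\end{proof}

\section{Calculations}\label{sec:calc}

Given a function $F$ on the integer points of a box, let $\{F\ge r\}$ denote the union of the unit cubes all of whose vertices satisfy $F\ge r$.

Fix a characteristic vector $K$ for $G$. For $x\in\Z^{|G|}$, the grading of $K+2\PD[x]$ is a constant plus $2\omega(x)$, where
$$\omega(x)=\sum_{\text{edges }uv}x_ux_v+\sum_v\Big(c_vx_v-m_v\frac{x_v(x_v-1)}2\Big).$$
Here $m_v=-v\cdot v$ and $\langle K,v\rangle=2c_v+m_v$, so the integers $c_v$ can be prescribed freely. Separating the degrees and the dimensions of cubes splits $CL$, as a complex of abelian groups, into the cubical chain complexes of the sets $\{\omega\ge r\}$. By Theorem~\ref{thm:main}, the homology of each such set is a summand of $HF^-(Y(G))$, and its cohomology is a summand of $HF^+(-Y(G))$.

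\subsection{Prescribing the weight function}

By attaching leaves, we can replace the quadratic terms at the vertices by arbitrary functions.

\begin{lemma}\label{lem:simulate}
Let $T$ be a tree. For each vertex $v$, let $\phi_v$ be an integer-valued function on a finite interval of integers. On the product of these intervals, put
$$F(x)=\sum_{\text{edges }uv}x_ux_v+\sum_v\phi_v(x_v).$$
Then there are a unimodular negative-definite tree $G$, a vector $K$ and an integer $r$ such that $H_*(\{F\ge0\})$ is a direct summand of $H_*(\{\omega\ge r\})$.
\end{lemma}

\begin{proof}
Enlarge each interval by one point at each end. Extend $\phi_v$ by values so negative that $F<0$ on the boundary of the enlarged box. Choose $m_v$ large, and in particular at least the degree of $v$ plus two. Comparing second differences, we can write
$$\phi_v(x)=\mathrm{const}+c_vx-m_v\frac{x(x-1)}2+\sum_j\max(0,x-s_{v,j})$$
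for a finite list of integers $s_{v,j}$. Let $-r$ be the sum of the constants. We attach to $T$ two kinds of branches, each beginning with a vertex of square $-M$, where $M$ depends on the branch and exceeds a large constant $M_0$.

For each $s=s_{v,j}$, attach to $v$ a \emph{switching} leaf, with $c=-s$. If $y$ is its coordinate, it contributes $y(x_v-s)-My(y-1)/2$ to $\omega$. The maximum of this over $y\in\{0,1\}$ is $\max(0,x_v-s)$, and the values at $y=-1$ and $y=2$ are very negative.

An \emph{inert} branch is a linear chain whose first vertex has $c=-\lfloor M/2\rfloor$, and whose other vertices, if any, have $m\ge2$ and $c=-1$. Let $y$ be the first coordinate and $z_i$ the others. The terms involving the $z_i$ sum to at most
$$yz_1-\sum z_i^2+\sum z_iz_{i+1}\le yz_1-z_1^2/2.$$
So the branch contributes at most $0$ when $y=0$, and a very negative amount when $y=\pm1$.

Let $\Omega$ be the region in which the coordinates on $T$ lie in the enlarged box, those of the switching leaves lie in $[-1,2]$, and the first coordinates of the inert branches lie in $[-1,1]$. For $M_0$ large, independently of the number of inert branches, we have $\omega-r\le F$ on $\Omega$ and $\omega<r$ on $\partial\Omega$. So $Z=\Omega\cap\{\omega\ge r\}$ is a union of components of $\{\omega\ge r\}$, and it projects to $\{F\ge0\}$.

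Conversely, consider a cube in $\{F\ge0\}$. No function $x_v-s$ changes sign on it. So the values in $[0,1]$ of the switching coordinates which are optimal on the whole cube form a nonempty cube. Take the product of these two cubes, and set the inert coordinates to zero. These products form a subcomplex of $Z$ which projects onto $\{F\ge0\}$ with contractible fibers. Thus $H_*(\{F\ge0\})$ is a retract of $H_*(Z)$.

It remains to make $G$ unimodular and negative definite. Root $T$. For the branch $G_v$ consisting of $v$ and its descendants, let $\rho_v=\det G_v/\det(G_v-v)$, where determinants refer to the negative of the intersection form. Then $\rho_v=m_v-\sum1/\rho_u$, summed over the children $u$ of $v$, and $G$ is negative definite if all $\rho_v$ are positive. We work from the leaves to the root, keeping the determinants of sibling branches pairwise coprime. Then each fraction $\rho_v=a/b$, with $a=\det G_v$, is in lowest terms.

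Give each switching leaf a new large prime as its $M$. At each vertex $v$ of $T$ other than the root, add one inert leaf with $M=p$. This replaces $a/b$ by $(pa-b)/(pb)$. Choose $p$ large, congruent to $1$ modulo the primes dividing $b$, and divisible by all other primes which divide the determinants of the siblings of $G_v$ already treated. Then $p$ is coprime to $b$, and $pa-b$ is coprime to those determinants. The choice of $m_v$ ensures that $\rho_v>1$.

At the root, add inert leaves with new primes $M>M_0$ until $0<\rho=a/b<1/M_0$. This is possible because the sum of the reciprocals of the primes diverges. Choose positive integers $p,q$ with $pa-qb=1$. Attach the inert chain given by the negative continued fraction of $p/q$; its first entry exceeds $M_0$. The resulting tree is negative definite, with determinant $pa-qb=1$.
\end{proof}

\subsection{Examples with torsion}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
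Choose a finite two-dimensional simplicial complex with first homology $A$, and add all missing edges. This gives a complex $P$ with vertices $1,\dots,k$, with complete one-skeleton, and with $A$ a summand of $H_1(P)$. Let $\sigma_1,\dots,\sigma_n$ be its triangles. We construct a function $F$ as in Lemma~\ref{lem:simulate} such that $H_1(P)$ is a summand of $H_2(\{F\ge0\})$.

Put $C=8k$ and $x_j=j(C+1)$. For each $i$, choose a function $\delta_i\colon\Z\to\{0,\dots,C+1\}$ which changes by at most one at each step, such that $\delta_i(x_j+1)$ is $0$ if $i\in\sigma_j$ and $C+1$ otherwise. Let $a_i(s)=s+\delta_i(s)$. Let $F_i$ be an integer-valued function with $F_i(s+1)-F_i(s)=a_i(s)$; it is convex. Put $\psi_i(y)=\min_s(F_i(s)-sy)$. Then
$$\max_y\big(sy+\psi_i(y)\big)=F_i(s),$$
and the maximum is attained for $a_i(s-1)\le y\le a_i(s)$.

The tree $T$ has a central vertex and $k$ arms of length two. The central coordinate is $x\in[0,x_n+1]$. The $i$th arm has coordinates $y_i$, in a sufficiently long interval, and $t_i\in\{0,1,2\}$. Choose $L'\gg L\gg0$, and let $V(0)=L'$, $V(1)=-L$ and $V(2)=0$. Let $\vartheta(x)$ be $C$ if $x$ is one of the $x_j$, and $-1$ otherwise. Define
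$$F=3(L+x+1)+\vartheta(x)+\sum_i\Big((x+t_i)y_i+\psi_i(y_i)+V(t_i)-F_i(x+2)\Big).$$

Let $\overline F(x,t)$ be the maximum of $F$ over the $y_i$. If some $t_i=0$, then $\overline F\ge C$. Otherwise, with $S=\{i:t_i=1\}$, we have
$$\overline F=(3-|S|)(L+x+1)+\vartheta(x)-\sum_{i\in S}\delta_i(x+1).$$
This is at least $C$ if $|S|\le2$, or if $(x,S)=(x_j,\sigma_j)$ for some $j$. In all other cases it is negative. So $\{\overline F\ge0\}=\{\overline F\ge C\}$. Call this set $E$.

The set $\{F\ge0\}$ projects to $E$. Conversely, on a cube of $E$, the sum $x+t_i$ ranges over an interval $[s,s']$ of length at most two. If $y_i\in[a_i(s),a_i(s')]$, an interval of length at most four, then the $i$th term of $F$ is within $8$ of its maximum at each vertex of the cube. So the product of the cube with these $k$ intervals lies in $\{F\ge0\}$. The union of these products projects onto $E$ with star-shaped fibers. Thus $H_*(E)$ is a retract of $H_*(\{F\ge0\})$.

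Finally, we compute $H_*(E)$. Let $E_0$ be the union of the faces $t_i=0$ of the box. It is contractible and lies in $E$. In each coordinate $t_i$, merge the two edges into one. The cells of $E-E_0$ are then the products of a cell $c$ of the $x$-interval with the cube spanned by a set $S$ of the $t$-directions, the other $t_i$ being equal to $2$. Such a cell is present exactly when $|S|\le2$, or $c=\{x_j\}$ and $S=\sigma_j$.

Hence the chain complex of $(E,E_0)$ is the cone of the projection
$$\big(P^{(1)}\times[0,x_n+1]\big)\cup\bigcup_j\big(\sigma_j\times\{x_j\}\big)\longrightarrow[0,x_n+1].$$
The space on the left is homotopy equivalent to $P$, so $H_2(E)\cong H_1(P)$.

By Lemma~\ref{lem:simulate}, $A$ is a summand of $H_2(\{\omega\ge r\})$ for a unimodular negative-definite tree $G$. It is then also a summand of $H^3(\{\omega\ge r\})$. The theorem now follows from Theorem~\ref{thm:main}.
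\end{proof}

\subsection{Further questions}

Several natural refinements are not proved here. We treat only negative-definite graphs, whereas Zemke's theorem modulo two allows all plumbing trees. Definiteness is used to keep every intermediate manifold a rational homology sphere, and in the estimates of Lemma~\ref{lem:wind}.

The equivalence of Theorem~\ref{thm:main} depends on choices. We have not shown that its projection to $\mathbb H^0$ is the cobordism map $T^+$ of \cite{OSplumb}, or that it respects the conjugation symmetry. Nor do we determine the Seiberg--Witten Floer spectrum, as \cite{DSS} does for almost rational graphs.

Finally, Theorem~\ref{thm:torsion} makes no claim about $\widehat{HF}$. By Theorem~\ref{thm:main}, whether $\widehat{HF}(Y(G))$ can have torsion is now a question about the relative homology groups $H_*(\{\omega\ge r\},\{\omega\ge r+1\})$.

\end{document}
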